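\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\sK}{\mathsf K}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Global stability of the radial Buckley--Leverett wave]
{On the injection of water into an oil reservoir: global stability of the radial shock-fan composite wave}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Buckley--Leverett system; post-sonic shock; shock-fan composite wave; hodograph transformation; viscous fingering; global stability.}

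\begin{abstract}
This paper concerns the injection of water from a point well into a plane porous medium filled with oil, modelled by the Buckley--Leverett system without capillarity. In a homogeneous medium the problem has a radial self-similar solution, made of a post-sonic shock and a fan. Linear theory has long predicted that such waves are stable when the total mobility is smaller behind the shock than ahead of it. We prove this prediction for the nonlinear system, globally in time and without symmetry, for all Corey models with exponents greater than one. We construct global entropy solutions for slightly heterogeneous media and for perturbed initial waves, and we show that their shocks become circular. The injected water may be more mobile than the oil. For a general fractional flow $f$ and total mobility $\lambda$ the proof needs a second condition, $(\lambda f')'<0$ in the fan. This condition is sharp: if $(\lambda f')'>0$ somewhere in the fan, then the radial wave is nonlinearly unstable and the injection problem has infinitely many entropy solutions. The proofs use a hodograph transformation which fixes the shock and the fan at the same time.
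\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Injection from a point well}
The flow of water and oil through a horizontal porous layer, with capillarity neglected, is governed by the Buckley--Leverett system
\begin{equation}\label{BL}
\left\{
\begin{array}{l}
s_t+\dv\big(f(s)v\big)=2\pi\delta_0,\\[3pt]
\dv v=2\pi\delta_0,\qquad v=-\lambda(s)K(x)\nabla p,
\end{array}
\right.\qquad x\in\R^2 .
\end{equation}
Here $s\in[0,1]$ is the water saturation, $v$ the total velocity, $p$ the pressure, $f$ the fractional flow, $\lambda$ the total mobility, and $K$ the symmetric positive definite permeability matrix. The Dirac mass is a well which injects pure water. Darcy's law is imposed for $x\ne0$, and the velocity is normalized by
\begin{equation}\label{norm}
v(t,\cdot)-x/|x|^2\in L^2(\R^2).
\end{equation}
An entropy solution is a weak solution which satisfies, for $x\neq0$ and all $c\in[0,1]$,
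\[
|s-c|_t+\dv\big(\mathrm{sgn}(s-c)(f(s)-f(c))v\big)\le0 .
\]
The \emph{well problem} is (\ref{BL}, \ref{norm}) with the initial data
\begin{equation}\label{init}
s(0,x)=0 .
\end{equation}

In one dimension, or in radial symmetry, the velocity is known in advance. Buckley and Leverett \cite{BuLe} and Welge \cite{We} solved this case by a shock with a fan attached to its back. Without symmetry the saturation is transported by a velocity which is no smoother than the saturation itself, and there is no general existence theory; see the discussion in \cite{ChNe}. Schroll and Tveito \cite{ScTv} obtained local classical solutions for smooth data, and Luckhaus and Plotnikov \cite{LuPl} studied a generalized notion of solution. Chemetov and Neves \cite{ChNe} obtained global solutions after adding a Brinkman term to Darcy's law.

The main question about the Buckley--Leverett wave is whether it breaks into fingers. A sharp interface between two fluids is unstable when the displacing fluid is the more mobile one \cite{SaTa}. For a shock followed by a fan, the linear analyses of Hagoort \cite{Ha}, Chorin \cite{Cho}, and Yortsos and Hickernell \cite{YoHi} point to a different criterion, namely the ratio of the total mobilities on the two sides of the shock. Radial flows were analysed by Yortsos \cite{Yo}, and a recent linear study of a two-component model is \cite{ChKu}. Global nonlinear stability has been proved when there is no fan, for instance by Siegel, Caflisch and Howison \cite{SCH} for the Muskat problem and by Cheng, Coutand and Shkoller \cite{CCS} for one-phase Hele-Shaw flow with injection. A curved fan coupled to Darcy's law was constructed by Castro, Faraco and Gebhard \cite{CFG}, for a gravity-driven model with constant mobility, for analytic interfaces and for a short time. In the unstable Muskat problem with a viscosity jump, mixing zones are obtained by convex integration in \cite{LVM}.

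We know of no global-in-time stability theorem for a shock-fan composite wave of (\ref{BL}) with nonconstant mobility. The present paper proves one. The difficulty is that, in the usual physical models, the mobility increases towards the well at every point of the fan. The whole fan is therefore adversely stratified, even when the shock is stable.

\subsection{The radial shock-fan composite wave}
We assume throughout that $f,\lambda\in C^1[0,1]\cap C^\infty(0,1)$, $\lambda>0$, $f(0)=0$, $f(1)=1$, $f'(1)=0$, and that the following holds.
\begin{description}
\item[(A1)] There is $s_*\in(0,1)$ such that $D:=f(s_*)/s_*=f'(s_*)$, $f(s)\le Ds$ on $[0,s_*]$, and $f''<0$ on $[s_*,1)$. Moreover
\[
\mu(s):=-\frac{\lambda'(s)f'(s)}{\lambda(s)f''(s)}\to0\quad\text{as }s\to1 .
\]
\end{description}
Define the decreasing function $S:(-\infty,0]\to[s_*,1)$ by $f'(S(\zeta))=De^{2\zeta}$. For $K=I$ the well problem has the solution
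\begin{equation}\label{radial}
v=\frac{x}{|x|^2},\qquad
s=\begin{cases}S(\zeta),&\zeta<0,\\ 0,&\zeta>0,\end{cases}
\qquad\text{where } |x|^2=2Dte^{2\zeta}.
\end{equation}
The shock $\zeta=0$ is \emph{post-sonic}: it moves with the characteristic speed of the state $s_*$ behind it. We set
\[
\theta:=\sup_{[s_*,1)}\mu\ \ge0
\]
and consider two further assumptions:
\begin{description}
\item[(A2)] $\lambda(s_*)<\lambda(0)$;
\item[(A3)] $(\lambda f')'<0$ on $[s_*,1)$.
\end{description}
Assumption (A2) is the classical condition on the shock mobility ratio. Since $(\lambda f')'=\lambda f''(1-\mu)$, assumption (A3) is equivalent to $\theta<1$, while $\theta>1$ means that $(\lambda f')'>0$ somewhere in the fan.

\subsection{Main theorems}
Let $(r,y)$ be polar coordinates, $y\in\T=\R/2\pi\mathbb Z$, and put $\tau=\log t$ and $Q^-=\T\times(-\infty,0)$. Let $u(\tau,y,\zeta)$, $\zeta\le0$, be a Lipschitz function with $|u|,|u_\zeta|\le\frac12$. The curves
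\begin{equation}\label{curves}
r^2=2Dte^{2\zeta}\big(1+u(\tau,y,\zeta)\big),\qquad\zeta\le0,
\end{equation}
are nested and shrink to the well as $\zeta\to-\infty$. We put $s=S(\zeta)$ on the curve with label $\zeta$, and $s=0$ outside the curve $\zeta=0$. The shape of the shock is described by $h:=u|_{\zeta=0}$.

\begin{defn}
The function $u$ is a \emph{flood} if this saturation, with its Darcy velocity, is an entropy solution of (\ref{BL}, \ref{norm}).
\end{defn}

A flood defined for $-\infty<\tau<\tau_1$ solves the well problem, because $s$ is supported in $r^2\le3Dt$. The radial wave is $u=0$.

We write $|\cdot|_j$ for the norm of $H^j(\T)$, $\|\cdot\|_j$ for the norm of $L^2_\zeta H^j_y$, and $\|\cdot\|_{j,\infty}$ for the norm of $L^\infty_\zeta H^j_y$. For functions on $Q^-$ we define
\[
N_k(u)=\|u\|_k+\|u_\zeta\|_{k-1}+|h|_k,\qquad
\cN_k(u)=N_k(u)+\|u_\zeta\|_{k-3,\infty},
\]
and we denote by $\cX^k$ the Banach space with norm $\cN_k$. The heterogeneity of the medium is measured by
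\[
[K]_j=\max_{|\alpha|\le j}\ \sup_{x\ne0}\ \big(1+\big|\log|x|\big|\big)\,|x|^{|\alpha|}\,\big|\partial_x^\alpha(K-I)(x)\big| .
\]
This is finite, for example, if $K-I$ is smooth, has compact support and vanishes at the well.

\begin{thm}\label{main}
{\rm({\bf Global stability})} Assume {\rm(A1)--(A3)}. Let $k\ge8$ be an integer and $0<\gamma<1-\theta$. There are positive constants $\varepsilon_0,\varepsilon_1,C$ such that the following statements hold whenever $[K]_{k+4}\le\varepsilon_0$.
\begin{enumerate}
\item The well problem has a solution for all $t>0$. It is given by a flood $u^K$ with $\cN_k(u^K)\le C[K]_{k+4}$ for all $\tau\in\R$.
\item For every $t_0>0$ and every $u_0$ with $\cN_k(u_0)\le\varepsilon_0$, there is a flood $u$ for $t\ge t_0$ which equals $u_0$ at $t=t_0$. It satisfies
\[
\cN_k(u)\le C\Big(\frac t{t_0}\Big)^{-\gamma}\cN_k(u_0)+C[K]_{k+4},\qquad
N_{k-3}(u-u^K)\le C\Big(\frac t{t_0}\Big)^{-\gamma}N_{k-3}(u-u^K)\big|_{t=t_0}.
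\]
\item These floods satisfy $\cN_k\le\varepsilon_1$, and they are unique among floods with this bound.
\item Their shocks become circular: $|h|_{k-1}\to0$ as $t\to\infty$.
\end{enumerate}
\end{thm}

For $K=I$, part (2) is the asymptotic stability of the radial wave. The next theorem shows that (A2) alone does not suffice.

\begin{thm}\label{nonuniq}
{\rm({\bf Instability and non-uniqueness})} Assume {\rm(A1)}, {\rm(A2)} and $\theta>1$. Let $K=I$ and $k\ge8$. There are an integer $n\ge1$, numbers $\beta,t_1>0$, a function $U(\zeta)\not\equiv0$, and a flood $u$ for $0<t\le t_1$ such that
\[
\cN_k(u)\le Ct^\beta,\qquad N_k\big(u-t^\beta U(\zeta)\cos ny\big)\le Ct^{2\beta}.
\]
In particular, the radial wave is nonlinearly unstable, and the rotations of $u$ give infinitely many entropy solutions of the well problem.
\end{thm}

\begin{rem}
In the appendix we show that (A1) and (A3) hold for every Corey model with exponents greater than one. For these models Theorem \ref{main} requires only $\lambda(s_*)<\lambda(0)$. If instead $\lambda(s_*)>\lambda(0)$, the linearized problem has unbounded growth exponents (Lemma \ref{modes}). For quadratic relative permeabilities, (A2) says that the oil is less than three times as viscous as the water. Lemma \ref{modes} also shows that, when $\theta>0$, the exponent $1-\theta$ cannot be improved for the linearized problem.
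\end{rem}

\subsection{Overview}
Post-sonic shocks and a hodograph transformation also appear in Lai's construction of interacting composite waves for a van der Waals gas \cite{Lai}; see also \cite{LaiSheng}. There the type of a shock is not known in advance. It is found to be post-sonic by differentiating along the shock. The flow behind the shock is then constructed in a hodograph plane, and a sign condition on the Jacobian carries it back to the physical plane. Step 1 below adapts the argument for the type of the shock to a system in which the velocity is nonlocal.

\vskip 2pt\noindent
{\it Step 1.} We differentiate the back state along the shock. The resulting equation is damped, and it forces a shock issued from the well to be post-sonic.

\vskip 2pt\noindent
{\it Step 2.} We take the saturation as an independent variable. Level curves were used in a similar way in \cite{CFG}. Since the shock is post-sonic, it obeys the same equation as the level curves of the fan. The free boundary problem becomes a single equation $u_\tau+u=w-1$ on a fixed half cylinder, where $w$ is the flux through the level curves.

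\vskip 2pt\noindent
{\it Step 3.} We weight the $L^2$ norm of $u$ by the total variation of $1/\lambda$, including its jump. In this norm the stabilizing and the destabilizing parts of the linearized flow have no cross term. The fan produces growth at rate at most $\theta$, the expansion of the wave produces decay at rate $1$, and the shock gains half a derivative.

\vskip 2pt\noindent
{\it Step 4.} The map $u\mapsto w$ loses one derivative. Alinhac's good unknown \cite{Al} isolates this loss in a transport term. We obtain a one-sided Lipschitz estimate for the nonlinear equation and a bound for the Jacobian.

\vskip 2pt\noindent
{\it Step 5.} A Galerkin approximation gives the global solution. When $\theta>1$, the same estimates produce a solution which leaves the radial wave along an unstable mode. The idea of deriving non-uniqueness from the instability of a self-similar solution is due to Jia and \v Sver\'ak \cite{JiSv} and Vishik \cite{Vi}.

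\vskip 2pt
Section 2 contains Step 1. Section 3 introduces the hodograph transformation and studies the linearized system. Section 4 proves Theorems \ref{main} and \ref{nonuniq}.

\section{Self-similar variables and the type of the shock}

\subsection{The system on a cylinder}
Let $z=\log\big(r/\sqrt{2Dt}\big)$. We introduce a stream function $\psi$ by requiring that the radial and angular components of $rv$ be $\psi_y$ and $-\psi_z$. The second equation of (\ref{BL}) and (\ref{norm}) say that $\psi-y$ is single-valued and has a square integrable gradient on $\T\times\R$.

Let $\sK$ be the matrix of $K^{-1}$ in the polar frame, with the signs of the off-diagonal entries reversed. If $[K]_j$ is small, the derivatives of $\sK-I$ in $(y,z)$ up to order $j$ are bounded by $C[K]_j/(1+|\log r|)$. Darcy's law reads $(-p_z,p_y)^T=\lambda^{-1}\sK(\psi_y,\psi_z)^T$. Hence
\begin{equation}\label{ell}
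\dv_{y,z}\big(\lambda(s)^{-1}\sK\,\nabla_{y,z}\psi\big)=0 .
\end{equation}
Conversely, let $\psi$ solve (\ref{ell}). The integral over $\T$ of the second component of $\lambda^{-1}\sK\nabla\psi$ is independent of $z$ and square integrable in $z$, so it vanishes. Thus a single-valued pressure exists. By the Lax--Milgram theorem, $s$ determines $v$ uniquely.

Where $s$ is Lipschitz, the first equation of (\ref{BL}) becomes
\begin{equation}\label{sat}
De^{2z}(2s_\tau-s_z)+f'(s)(\psi_ys_z-\psi_zs_y)=0 .
\end{equation}
On a curve $z=Z(\tau,y)$ we denote by $w=\psi_y+\psi_zZ_y$ the flux per unit angle. If the curve is a shock with back state $\sigma$ and front state $0$, the Rankine--Hugoniot relation is
\begin{equation}\label{RH}
De^{2Z}(1+2Z_\tau)=\frac{f(\sigma)}{\sigma}\,w .
\end{equation}

\subsection{The shock must be post-sonic}
The next proposition explains why the back state of a flood is taken to be $s_*$.

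\begin{prop}\label{type}
Consider a weak solution for $-\infty<\tau<\tau_1$ which vanishes ahead of a $C^1$ shock $z=Z(\tau,y)$, with $Z$ bounded. Suppose that $s$ and $\psi$ are $C^1$ up to the back side of the shock, and that $w\ge c$ and $s_z\le-c$ there for some $c>0$. Suppose also that the back state $\sigma$ stays in a compact interval of $(0,1)$ which contains $s_*$ and on which $f''<0$. Then $\sigma\equiv s_*$.
\end{prop}

\begin{proof}
We have $\sigma_\tau=s_\tau+Z_\tau s_z$ and $\sigma_y=s_y+Z_ys_z$. From (\ref{sat}) and (\ref{RH}) we get
\[
2De^{2Z}\sigma_\tau-f'(\sigma)\psi_z\sigma_y
=s_z\big(De^{2Z}(1+2Z_\tau)-f'(\sigma)w\big)
=\frac{s_zw}{\sigma}\big(f(\sigma)-\sigma f'(\sigma)\big).
\]
The function $f(\sigma)-\sigma f'(\sigma)$ vanishes at $s_*$, and its derivative $-\sigma f''(\sigma)$ has a positive lower bound on the interval. Multiply the identity by $\sigma-s_*$ and evaluate it at a maximum point in $y$ of $(\sigma-s_*)^2$. The locally Lipschitz function $M(\tau)=\max_y(\sigma-s_*)^2$ then satisfies $M'\le-c'M$ almost everywhere, with $c'>0$. Since $M\le1$ on $(-\infty,\tau_1)$, it vanishes identically.
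\end{proof}

The shocks in \cite{Lai} have a variable back state and are envelopes of characteristics. Here the back state is constant, and the shock is itself a characteristic of the flow behind it.

\section{Hodograph transformation}

\subsection{The system in the hodograph plane}
Let $Q=\T\times\R$ and $Q^+=\T\times(0,\infty)$. We always extend $u$ to $Q^+$ by $u=e^{-\zeta}h$. This changes $N_k$ and $\cN_k$ by bounded factors only. The inverse hodograph map is
\[
\Phi(y,\zeta)=(y,X),\qquad X=\zeta+\tfrac12\log(1+u).
\]
Its Jacobian $X_\zeta=1+u_\zeta/(2(1+u))$ is at least $\frac12$, so $\Phi$ is a bi-Lipschitz map of $Q$ onto the $(y,z)$-cylinder. In the new variables the reciprocal mobility is the fixed function
\[
m(\zeta)=1/\lambda(S(\zeta))\quad(\zeta<0),\qquad m(\zeta)=1/\lambda(0)\quad(\zeta>0).
\]
Using $S'=2f'(S)/f''(S)$, we define
\[
\rho:=\tfrac12m'=\mu(S)\,m\quad(\zeta<0),\qquad b:=\tfrac12\big(m(0-)-m(0+)\big).
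\]
Thus $\rho$ is bounded, $\rho\le\theta m$, and (A2) means $b>0$.

From now on $\nabla=(\partial_y,\partial_\zeta)$, $\partial=\partial_y$, $e_1=(1,0)$, and $\sK$ stands for $\sK\circ\Phi$. Put
\[
\Psi=\psi\circ\Phi,\quad G=(\psi_y,\psi_z)\circ\Phi,\quad H=m\sK G,\quad
B_1=\frac{G_2}{2(1+u)},\quad B_2=\frac{H_1}{2(1+u)} .
\]
The chain rule and (\ref{ell}) give
\begin{equation}\label{hod}
\nabla\Psi=G+B_1\nabla u,\qquad \Theta:=H+B_2\,(u_\zeta,-u_y),\qquad\dv\Theta=0\quad\text{in }Q .
\end{equation}
Indeed $\Theta=(X_\zeta H_1,\,H_2-X_yH_1)$. The flux through the curves (\ref{curves}) is $w=\Psi_y$. We shall see that the saturation equation becomes
\begin{equation}\label{evol}
u_\tau=F(\tau,u):=-u+w-1\qquad\text{for }\zeta\le0 .
\end{equation}

We use the Moser estimates on $\T$ (see \cite[Chap.~13]{Ta}):
\begin{equation}\label{moser}
|\partial^ia\,\partial^lc|_0\lesssim|a|_{L^\infty}|c|_{i+l}+|a|_{i+l}|c|_{L^\infty},\qquad |\Gamma(a)|_j\lesssim|a|_j .
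\end{equation}
In the second estimate $\Gamma$ is smooth, $\Gamma(0)=0$, and the constant depends on $|a|_{L^\infty}$. For $j\ge2$ let $\cA^j$ be the space of functions on $Q$ with norm $\|a\|_j+\|a\|_{1,\infty}$. It is a Banach algebra, because
\begin{equation}\label{tame}
\|ac\|_j\lesssim\|a\|_{1,\infty}\|c\|_j+\|a\|_j\|c\|_{1,\infty}.
\end{equation}
We also use the inequality $\|a\|_{j,\infty}\lesssim\|a\|_j+\|a_\zeta\|_j$.

Let $\dot H^1$ be the space of functions on $Q$ with gradient in $L^2$, modulo constants, with the inner product $(\phi,\chi)_m=\int_Qm\nabla\phi\cdot\nabla\chi$ and the norm $\|\cdot\|_m$. The space $C_c^\infty(Q)$ is dense in it, and $|\chi_y(\cdot,0)|_{-1/2}\lesssim\|\chi\|_m$.

\begin{lem}\label{vel}
Let $k\ge5$ and $\cN_k(u)+[K]_{k+1}\le\varepsilon$, where $\varepsilon$ is small. The solution of {\rm(\ref{hod})} with $\Psi-y\in\dot H^1$ has the following properties.
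\begin{enumerate}
\item $\|G-e_1\|_{k-1}+\|G-e_1\|_{k-2,\infty}+\|w-1\|_{k-2,\infty}+N_{k-2}(F)\lesssim N_k(u)+[K]_{k+1}$.
\item $B_1$ and $B_2-\frac m2$ are $O(\varepsilon)$ in $W^{1,\infty}(Q^\pm)$, and their traces on $\zeta=0\pm$ are $O(\varepsilon)$ in $C^1(\T)$.
\item The map $(\tau,u)\mapsto\nabla\Psi-e_1$ is Lipschitz from a small ball of $\cX^k$ to $\cA^{k-1}$, and it is analytic if $K=I$. If in addition $u\in\cX^{k+1}$, then $\nabla\Psi-e_1$ and $G-e_1$ belong to $\cA^k$.
\end{enumerate}
\end{lem}

\begin{proof}
{\bf 1.} For a vector field $\mathbf f\in L^2(Q)$ let $\mathcal P\mathbf f=\nabla\phi$, where $\phi\in\dot H^1$ solves $\dv(m\nabla\phi+\mathbf f)=0$. Since $m$ does not depend on $y$, we have $\|\mathcal P\mathbf f\|_j\lesssim\|\mathbf f\|_j$ for all $j$. Next, $\|\phi_y\|_{1,\infty}\lesssim\|\nabla\phi\|_2$. Also $(m\phi_\zeta+\mathbf f_2)_\zeta=-\partial(m\phi_y+\mathbf f_1)$, which gives $\|m\phi_\zeta+\mathbf f_2\|_{1,\infty}\lesssim\|\mathbf f\|_2$. Hence $\mathcal P$ is bounded on $\cA^j$ for $j\ge2$.

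{\bf 2.} Eliminating $G$ from (\ref{hod}) gives $\Theta=m(I+A)\nabla\Psi$. The matrix $A$ is a rational function of $(u,\nabla u,\sK-I)$ which is regular and vanishes at the origin. The function $(1+|\log r|)^{-1}$ is square integrable in $\zeta$, uniformly in $\tau$. So (\ref{moser}) shows that $\|\sK-I\|_k+\|\sK-I\|_{k-1,\infty}\lesssim[K]_{k+1}$, and that $\sK-I\in\cA^{k-1}$ is a Lipschitz function of $(\tau,u)$. Therefore $A$ is $O(\varepsilon)$ in $\cA^{k-1}$, and $\|A\|_{k-1}\lesssim N_k(u)+[K]_{k+1}$. The function $\phi=\Psi-y$ solves
\[
\nabla\phi=\mathcal P\big(mA(e_1+\nabla\phi)\big).
\]
The Neumann series for this equation converges in $\cA^{k-1}$. By (\ref{tame}) it also converges in $\cA^k$ when $A\in\cA^k$. This proves (3). From (\ref{tame}) we also get $\|\nabla\phi\|_{k-1}\lesssim\|A\|_{k-1}$. The same bound follows for $\|G-e_1\|_{k-1}$, $\|\Theta-me_1\|_{k-1}$ and $N_{k-2}(\phi_y)$, with $\|A\|_{k-1}$ replaced by $N_k(u)+[K]_{k+1}$.

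{\bf 3.} We have
\begin{equation}\label{normal}
w_\zeta=\partial(G_2+B_1u_\zeta),\qquad(\Theta_2)_\zeta=-\partial(X_\zeta H_1).
\end{equation}
By the previous step, $w-1$ and $\Theta_2$ are bounded in $L^\infty_\zeta H^{k-2}_y$ by $C(N_k(u)+[K]_{k+1})$. The relations $w=G_1+X_yG_2$ and $\Theta_2=H_2-X_yH_1$ can be solved in the form
\begin{equation}\label{alg}
G=\Gamma(X_y,\sK)\,(w,\Theta_2/m)^T,\qquad\Gamma\text{ smooth},\quad\Gamma(0,I)=I .
\end{equation}
Since $\|u\|_{k-1,\infty}\lesssim N_k(u)$, this completes (1). Finally $\|u_\zeta\|_{2,\infty}\lesssim\varepsilon$, so both expressions in (\ref{normal}) are $O(\varepsilon)$ in $L^\infty$. We differentiate (\ref{alg}) in $Q^\pm$, where $m'$ is bounded, and find $\nabla G=O(\varepsilon)$ in $L^\infty(Q^\pm)$. Together with (1), this proves (2).
\end{proof}

\begin{lem}\label{equiv}
Let $u$ be Lipschitz and satisfy the assumptions of Lemma \ref{vel} for each $\tau$. The saturation defined by {\rm(\ref{curves})} gives a weak solution of {\rm(\ref{BL})} if and only if {\rm(\ref{evol})} holds. In that case $u$ is a flood.
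\end{lem}

\begin{proof}
In the fan we have $s_\tau=-X_\tau s_z$, $s_y=-X_ys_z$ and $s_z\ne0$. So (\ref{sat}) is equivalent to
\[
De^{2X}(1+2X_\tau)=f'(S)\,w .
\]
Since $e^{2X}=e^{2\zeta}(1+u)$ and $f'(S)=De^{2\zeta}$, this is (\ref{evol}) for $\zeta<0$. After integration in $\tau$ both sides of (\ref{evol}) are continuous in $\zeta$, so the equation holds on $\zeta=0$ as well. There it coincides with (\ref{RH}), because $f(s_*)/s_*=D$. The flux of water through the curve with label $\zeta$ is $2\pi f(S(\zeta))$, which tends to $2\pi$ as $\zeta\to-\infty$. This gives the source term.

Away from the well, entropy is produced only on the shock. For $0<c<s_*$ its density per unit angle is $2(f(c)-Dc)w$, and for other $c$ it is zero. This is nonpositive by (A1), since $w>0$.
\end{proof}

\subsection{The linearized system}
Let $B$ be Lipschitz on $Q^\pm$, and write $[B]=B|_{\zeta=0+}-B|_{\zeta=0-}$. Let $\eta\in H^1(Q)$ have trace $g$ on $\zeta=0$, and let $\chi\in C_c^\infty(Q)$. Integration by parts gives
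\begin{equation}\label{null}
\int_QB(\eta_\zeta\chi_y-\eta_y\chi_\zeta)=\int_{Q^+\cup Q^-}\eta\,(B_y\chi_\zeta-B_\zeta\chi_y)-\int_\T[B]\,g\,\chi_y(\cdot,0).
\end{equation}
For $\eta\in L^2(Q^-)$ and $g\in H^{1/2}(\T)$, define $\Lambda=\Lambda(\eta,g)\in\dot H^1$ by
\begin{equation}\label{Lambda}
(\Lambda,\chi)_m=\int_{Q^-}\rho\,\eta\,\chi_y-b\int_\T g\,\chi_y(\cdot,0)\qquad\text{for all }\chi\in\dot H^1 .
\end{equation}
Integrals over $\T$ are understood as $H^{1/2}$--$H^{-1/2}$ pairings. Clearly $\|\Lambda\|_m\lesssim\|\eta\|_0+|g|_{1/2}$. For $K=I$ we linearize (\ref{hod}) at $u=0$ and use (\ref{null}) with $B=m/2$. The linearization of (\ref{evol}) is then
\begin{equation}\label{lin}
u_\tau=-u+\Lambda(u,h)_y .
\end{equation}

For $\nu>0$ we introduce the energy
\[
e(\eta,g)=\int_{Q^-}(|\rho|+\nu)\eta^2+b\int_\T g^2 .
\]

\begin{lem}\label{diss}
Assume $b>0$ and let $\gamma'<1-\theta$. There are $\nu,c>0$ such that, with $\Lambda=\Lambda(\eta,g)$,
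\[
-e(\eta,g)+\int_{Q^-}(|\rho|+\nu)\eta\Lambda_y+b\int_\T g\Lambda_y(\cdot,0)\le-\gamma'e(\eta,g)-c|g|_{1/2}^2 .
\]
\end{lem}

\begin{proof}
Write $\rho=\rho_+-\rho_-$ with $\rho_\pm=\max(\pm\rho,0)$. Then $\Lambda=\Lambda^+-\Lambda^-$, where
\[
(\Lambda^+,\chi)_m=\int_{Q^-}\rho_+\eta\chi_y,\qquad
(\Lambda^-,\chi)_m=\int_{Q^-}\rho_-\eta\chi_y+b\int_\T g\chi_y(\cdot,0).
\]
We add these identities and take $\chi=\Lambda$. The cross terms cancel:
\[
\int_{Q^-}|\rho|\eta\Lambda_y+b\int_\T g\Lambda_y(\cdot,0)=\|\Lambda^+\|_m^2-\|\Lambda^-\|_m^2 .
\]
By the Cauchy--Schwarz inequality and $\rho_+\le\theta m$,
\[
\|\Lambda^+\|_m^2\le\int_{Q^-}\frac{\rho_+^2}{m}\eta^2\le\theta e .
\]
Let $\delta=(1-\theta-\gamma')/3$. If $\nu$ is small, then
\[
\nu\int_{Q^-}\eta\Lambda_y\le\delta\nu\|\eta\|_0^2+C_\delta\nu\big(\|\Lambda^+\|_m^2+\|\Lambda^-\|_m^2\big)\le2\delta e+\tfrac12\|\Lambda^-\|_m^2 .
\]
So the left side of the asserted inequality is at most $-(\gamma'+\delta)e-\frac12\|\Lambda^-\|_m^2$.

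Now test the equation for $\Lambda^-$ with $\chi=e^{-|\zeta||\partial|}\chi_0$, where $\chi_0$ has mean zero and $\partial\chi_0=|\partial|g$. Since $\|\chi\|_m\lesssim\big||\partial|^{1/2}g\big|_0$, we obtain $\big||\partial|^{1/2}g\big|_0\lesssim\|\Lambda^-\|_m+\|\eta\|_0$. Hence $|g|_{1/2}^2\le C_\nu(\|\Lambda^-\|_m^2+e)$, and the lemma follows for small $c$.
\end{proof}

We next look for solutions of (\ref{lin}) of the form $e^{\beta\tau}U(\zeta)\cos ny$. The resulting eigenvalue problem is of the type studied in \cite{HiYo,Yo}, where growth rates are bounded by the logarithmic derivative of the mobility. Set
\[
\alpha_n=\sup_{0\ne W\in H^1(\R)}\frac{\int_{-\infty}^0\rho W^2\,d\zeta-bW(0)^2}{\int_\R m\,(W^2+n^{-2}W'^2)\,d\zeta},\qquad n\ge1 .
\]

\begin{lem}\label{modes}
If $\alpha_n>0$, then {\rm(\ref{lin})} has a nonzero solution $e^{(\alpha_n-1)\tau}U(\zeta)\cos ny$ with $U\in H^1(-\infty,0)$ and $U'\in L^\infty$. If $b>0$ and $\theta>0$, then $\alpha_n\le\theta$ and $\alpha_n\to\theta$ as $n\to\infty$. If $b<0$, then $\alpha_n\ge cn$ for some $c>0$ and all large $n$.
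\end{lem}

\begin{proof}
By (A1), $\rho\to0$ as $\zeta\to-\infty$. So the numerator is a compact quadratic form on $H^1(\R)$, and a positive supremum is attained at some $W$. Let $U$ be the restriction of $W$ to $\zeta\le0$, which is not identically zero. The Euler--Lagrange equation says that
\[
\Lambda\big(U\cos ny,\,U(0)\cos ny\big)=\alpha_nn^{-1}W\sin ny .
\]
This gives the solution of (\ref{lin}). The same equation shows that $mU'\in H^1(-\infty,0)$, so $U'$ is bounded.

If $b>0$, then $\alpha_n\le\theta$ because $\rho\le\theta m$. A fixed test function supported where $\zeta<0$ and $\rho>(\theta-\delta)m$ gives $\liminf\alpha_n\ge\theta-\delta$. If $b<0$, take $W=e^{-n|\zeta|}$. The numerator is then $|b|+O(1/n)$ and the denominator is $O(1/n)$.
\end{proof}

\section{Global solutions and non-radial solutions}

In this section we assume (A1) and (A2), and we fix $\gamma<1-\theta$. The number $\gamma$ is negative when $\theta>1$.

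\subsection{A one-sided Lipschitz estimate}
For $\nu,\nu'>0$ we define
\[
(Y,Z)_k=\sum_{j=0}^k\Big(\int_{Q^-}(|\rho|+\nu)\,\partial^jY\,\partial^jZ+b\int_\T\partial^jY\,\partial^jZ\big|_{\zeta=0}\Big)
+\nu'\sum_{j=0}^{k-1}\int_{Q^-}\partial^jY_\zeta\,\partial^jZ_\zeta .
\]
Then $(Y,Y)_k$ is equivalent to $N_k(Y)^2$.

We compare a configuration $u$ in the medium $K$ with a smoother configuration $\bar u$, in two cases:
\begin{enumerate}
\item[(a)] $\bar u$ lies in the same medium, and we put $d=0$;
\item[(b)] $\bar u=0$ lies in the medium $I$, and we put $d=[K]_{k+4}$.
\end{enumerate}
Bars denote the quantities belonging to $\bar u$, and $\delta$ denotes a difference, such as $\delta G=G-\bar G$. In case (b), $\bar F=0$.

\begin{prop}\label{key}
Let $k\ge5$. There are $\nu,\nu',\varepsilon,C>0$ with the following property. If $u\in\cX^{k+1}$ and $\cN_k(u)+\cN_{k+3}(\bar u)+[K]_{k+4}\le\varepsilon$, then $Y=u-\bar u$ satisfies
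\begin{align}
\|\delta G\|_k&\le C\big(N_k(Y)+|\delta h|_{k+1/2}+d\big),\label{dG}\\
(Y,\delta F)_k&\le-\gamma\,(Y,Y)_k+Cd^2 .\label{mono}
\end{align}
\end{prop}

\begin{proof}
Put
\[
\cE=\varepsilon\big(N_k(Y)+|\delta h|_{k+1/2}+\|\delta G\|_k\big)+d .
\]
This is finite by Lemma \ref{vel}(3). We write $O(\cE)$ for a function whose $L^2$ norm is at most $C\cE$. For $0\le j\le k$ let $\eta=\partial^jY$ and $g=\partial^j\delta h$. The proof has four steps.

\vskip 2pt\noindent
{\bf 1.} {\it Products.} By Lemma \ref{vel}, applied with $k+3$, the functions $\bar u$, $\nabla\bar u$, $\bar G-e_1$, $\bar\sK-I$, $\bar B_1$ and $\bar B_2-\frac m2$ are $O(\varepsilon)$ in $L^\infty_\zeta H^k_y$. The corresponding unbarred functions, and hence the differences, are $O(\varepsilon)$ in $L^\infty_\zeta H^2_y$. By (\ref{moser}), $\|\delta\sK\|_k\lesssim\varepsilon\|Y\|_k+d$. We expand the difference of a product as $\bar a\,\delta c+\bar c\,\delta a+\delta a\,\delta c$, and we apply (\ref{tame}) to the last term. This gives
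\begin{equation}\label{const}
\|\delta H-m\,\delta G\|_k\lesssim\cE,\qquad\|\delta B_1\|_k+\|\delta B_2\|_k\lesssim\|\delta G\|_k+\|Y\|_k+d .
\end{equation}

Let $P$ be $u_y$ or $u_\zeta$, and let $B$ be $B_1$ or $B_2-\frac m2$. Then
\begin{align*}
\partial^j\delta(PB)={}&B\,\partial^j\delta P+P\,\partial^j\delta B+[\partial^j,\bar P]\delta B+[\partial^j,\bar B]\delta P\\
&+\big(\partial^j(\delta P\,\delta B)-\delta P\,\partial^j\delta B-\delta B\,\partial^j\delta P\big).
\end{align*}
The second term is $O(\cE)$ by (\ref{const}). The two commutators are bounded in $L^2$ by $C\varepsilon(\|\delta B\|_{k-1}+\|\delta P\|_{k-1})$. The last term has the same bound. For $j\ge2$ this follows from (\ref{moser}) applied to $\partial\delta P$ and $\partial\delta B$. For $j=1$ the term vanishes, and for $j=0$ it equals $-\delta P\,\delta B$. Since $\|\delta P\|_{k-1}\lesssim N_k(Y)$ and $m$ is independent of $y$, we conclude that
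\begin{equation}\label{prod}
\partial^j\delta(PB_i)=B_i\,\partial^j\delta P+O(\cE),\qquad i=1,2,\quad0\le j\le k .
\end{equation}
From (\ref{hod}), (\ref{const}) and (\ref{prod}) we obtain
\begin{align}
\nabla\partial^j\delta\Psi&=\partial^j\delta G+B_1\nabla\eta+O(\cE),\label{d1}\\
\partial^j\delta\Theta&=m\,\partial^j\delta G+B_2(\eta_\zeta,-\eta_y)+O(\cE).\label{d2}
\end{align}

\vskip 2pt\noindent
{\bf 2.} {\it The good unknown.} Define
\[
\Pi=\partial^j\delta\Psi-B_1\eta\quad\text{in }Q^-,\qquad
\Pi=\partial^j\delta\Psi-B_1\eta+e^{-\zeta(1+|\partial|)}\big([B_1]g\big)\quad\text{in }Q^+ .
\]
The last term removes the jump on $\zeta=0$. By Lemma \ref{vel}(2), its $H^1(Q^+)$ norm is at most $C\varepsilon|g|_{1/2}$, and $\eta\nabla B_1=O(\cE)$ in $Q^\pm$. So $\Pi\in\dot H^1$, and (\ref{d1}) gives
\begin{equation}\label{Pi}
\nabla\Pi=\partial^j\delta G+O(\cE).
\end{equation}

The field $\partial^j\delta\Theta$ is divergence free. We multiply (\ref{d2}) by $\nabla\chi$, integrate, and use (\ref{null}) with $B=B_2$. By Lemma \ref{vel}(2), $\nabla B_2=(0,\rho)+O(\varepsilon)$ in $L^\infty(Q^-)$, $\nabla B_2=O(\varepsilon)$ in $L^\infty(Q^+)$, and $[B_2]=-b+O(\varepsilon)$ in $C^1(\T)$. Together with (\ref{Pi}), this yields
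\[
\Big|(\Pi,\chi)_m-\int_{Q^-}\rho\eta\chi_y+b\int_\T g\chi_y(\cdot,0)\Big|\lesssim\cE\,\|\chi\|_m .
\]
Comparing with (\ref{Lambda}), we find
\begin{equation}\label{close}
\|\Pi-\Lambda(\eta,g)\|_m\lesssim\cE .
\end{equation}
We sum (\ref{Pi}) and (\ref{close}) over $j$ and get
\begin{equation}\label{dG2}
\|\delta G\|_k\lesssim\|Y\|_k+|\delta h|_{k+1/2}+\cE .
\end{equation}
For small $\varepsilon$ the term $\varepsilon\|\delta G\|_k$ in $\cE$ is absorbed. This proves (\ref{dG}), and also
\begin{equation}\label{E}
\cE\lesssim\varepsilon\big(N_k(Y)+|\delta h|_{k+1/2}\big)+d .
\end{equation}

\vskip 2pt\noindent
{\bf 3.} {\it Angular derivatives.} Since $\delta F=-Y+\partial\delta\Psi$, we have
\[
\partial^j\delta F=-\eta+\Lambda_y+\partial(B_1\eta)+\partial(\Pi-\Lambda)
\]
in $Q^-$, and also on $\zeta=0$ with the trace of $B_1$ taken from below. Choose $\gamma'\in(\gamma,1-\theta)$, and take $\nu$ and $c$ from Lemma \ref{diss}. That lemma controls the first two terms. The weights do not depend on $y$, and $\int_\T\eta\,\partial(B_1\eta)=\frac12\int_\T(\partial B_1)\eta^2$. So the third term contributes at most $C\varepsilon(\|\eta\|_0^2+|g|_0^2)$. By (\ref{close}), the fourth contributes at most $C\cE(\|\eta\|_0+|g|_{1/2})$. Let $E=\sum_{j\le k}e(\partial^jY,\partial^j\delta h)$. After decreasing $c$ if necessary, the first sum in $(Y,\delta F)_k$ is at most
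\begin{equation}\label{first}
-\gamma'E-c|\delta h|_{k+1/2}^2+C\cE\big(N_k(Y)+|\delta h|_{k+1/2}\big).
\end{equation}

\vskip 2pt\noindent
{\bf 4.} {\it The derivative in $\zeta$.} Let $j\le k-1$ and $\kappa=\partial^jY_\zeta$. By (\ref{normal}) and (\ref{prod}),
\[
\partial^j\delta F_\zeta=-\kappa+\partial^{j+1}\delta G_2+B_1\kappa_y+O(\cE)\quad\text{in }Q^- .
\]
We multiply by $\kappa$, integrate by parts in the third term, and use (\ref{dG2}). Since $\gamma'<1$, Young's inequality gives
\begin{equation}\label{second}
\sum_{j\le k-1}\int_{Q^-}\partial^jY_\zeta\,\partial^j\delta F_\zeta
\le-\gamma'\sum_{j\le k-1}\int_{Q^-}|\partial^jY_\zeta|^2+C_1\big(E+|\delta h|_{k+1/2}^2+\cE^2\big).
\end{equation}
Choose $\nu'$ so that $C_1\nu'\le\frac12\min(c,\gamma'-\gamma)$. We add $\nu'$ times (\ref{second}) to (\ref{first}) and use (\ref{E}). The result is
\[
(Y,\delta F)_k\le-\frac{\gamma+\gamma'}2(Y,Y)_k-\frac c2|\delta h|_{k+1/2}^2+C\varepsilon L^2+CdL+Cd^2,
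\]
where $L=N_k(Y)+|\delta h|_{k+1/2}$. For small $\varepsilon$, another use of Young's inequality gives (\ref{mono}).
\end{proof}

\subsection{Approximate solutions and the Jacobian}
Let $k\ge8$. We fix $\varepsilon_1$ so small that Proposition \ref{key} applies, at the levels $k$ and $k-3$, whenever each of the three terms in its smallness hypothesis is at most $\varepsilon_1$. We also require that $\cN_k(u)\le\varepsilon_1$ imply $|u|,|u_\zeta|\le\frac12$. We assume $[K]_{k+4}\le\varepsilon_1$.

Let $P_\ell$ be the projection onto the Fourier modes in $y$ of order at most $\ell$. We consider
\begin{equation}\label{gal}
u_\tau=P_\ell F(\tau,u),\qquad u|_{\tau=\tau_0}=P_\ell u_0 .
\end{equation}
By Lemma \ref{vel}(3) and the identity $F_\zeta=-u_\zeta+\partial\Psi_\zeta$, the right side is Lipschitz on a small ball of $P_\ell\cX^k$. So (\ref{gal}) is an ordinary differential equation in that space, and its solution can be continued as long as $\cN_k(u)\le\varepsilon_1$. The projection $P_\ell$ is self-adjoint for $(\cdot,\cdot)_k$, and it does not increase $\cN_k$.

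The norm $N_k$ does not control the Jacobian of the hodograph map pointwise. The next lemma does.

\begin{lem}\label{jac}
Let $u$ solve {\rm(\ref{gal})} with $\cN_k(u)\le\varepsilon_1$. Then, with $\gamma_1=1-C\varepsilon_1$ and with norms taken over $Q^-$,
\[
\|u_\zeta(\tau)\|_{k-3,\infty}\le e^{-\gamma_1(\tau-\tau_0)}\|u_\zeta(\tau_0)\|_{k-3,\infty}
+C\int_{\tau_0}^\tau e^{-\gamma_1(\tau-\tau')}\big(N_k(u(\tau'))+[K]_{k+4}\big)\,d\tau' .
\]
\end{lem}

\begin{proof}
For almost every $\zeta<0$, the function $\kappa=u_\zeta(\tau,\cdot,\zeta)$ satisfies
\[
\kappa_\tau=-\kappa+P_\ell\,\partial(G_2+B_1\kappa)
\]
by (\ref{normal}). Take the $H^{k-3}(\T)$ inner product with $\kappa$. After one integration by parts in the term of highest order, the contribution of $\partial(B_1\kappa)$ is at most $C|B_1|_{k-2}|\kappa|_{k-3}^2$. Lemma \ref{vel}(1) gives $|B_1|_{k-2}\lesssim\varepsilon_1$ and $|G_2|_{k-2}\lesssim N_k(u)+[K]_{k+4}$. The estimate now follows from Gronwall's inequality.
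\end{proof}

We decrease $\varepsilon_1$ so that $\gamma_1>\max(\gamma,0)$.

\begin{lem}\label{limit}
\leavevmode
\begin{enumerate}
\item Two floods $u,\bar u$ in the same medium with $\cN_k\le\varepsilon_1$ satisfy
\begin{equation}\label{contr}
N_{k-3}(u-\bar u)(\tau)\le Ce^{-\gamma(\tau-\tau')}N_{k-3}(u-\bar u)(\tau'),\qquad\tau\ge\tau' .
\end{equation}
\item Suppose that the solutions $u^\ell$ of {\rm(\ref{gal})} exist on $[\tau_0,\tau_1]$ for all large $\ell$, with $\cN_k(u^\ell)\le\varepsilon_1$. Then they converge in the norm $N_{k-3}$, uniformly in $\tau$, to a flood with initial value $u_0$.
\item If floods with $\cN_k\le\varepsilon_1$ converge in the norm $N_{k-3}$, locally uniformly in $\tau$, then the limit is a flood.
\end{enumerate}
In {\rm(2)} and {\rm(3)}, bounds in the norms $N_k$ and $\cN_k$ pass to the limit.
\end{lem}

\begin{proof}
By Lemmas \ref{vel} and \ref{equiv}, such a flood solves (\ref{evol}) and is Lipschitz in $\tau$ for the norm $N_{k-2}$. We apply (\ref{mono}) at the level $k-3$, in case (a). It gives $\frac{d}{d\tau}(Y,Y)_{k-3}\le-2\gamma(Y,Y)_{k-3}$ for $Y=u-\bar u$, and this proves (1).

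Since $N_{k-2}(F(\tau,u^\ell))$ is bounded, $u^\ell$ solves (\ref{evol}) up to an error of size $O(1/\ell)$ in $N_{k-3}$. The computation just made then shows that $(u^\ell)$ is a Cauchy sequence in that norm, uniformly on $[\tau_0,\tau_1]$. The limit $u$ inherits the bounds in $N_k$ and $\cN_k$ by weak lower semicontinuity. By interpolation $|h^\ell-h|_{k-5/2}\to0$. So (\ref{dG}), at the level $k-3$, gives $G^\ell\to G$ and hence $w^\ell-w\to0$ in $L^2(Q)$. Thus $u$ solves (\ref{evol}). Its first derivatives are bounded, so it is a flood by Lemma \ref{equiv}. This proves (2), and the same passage to the limit proves (3).
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Here $\gamma>0$.

\vskip 2pt\noindent
{\bf 1.} {\it The Cauchy problem.} Let $u$ solve (\ref{gal}). As long as $\cN_k(u)\le\varepsilon_1$, case (b) of Proposition \ref{key} gives
\[
\frac{d}{d\tau}(u,u)_k=2(u,F)_k\le-2\gamma(u,u)_k+C[K]_{k+4}^2 .
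\]
We integrate this inequality and insert the result into Lemma \ref{jac}. Since $\gamma_1>\gamma$, we obtain
\begin{equation}\label{glob}
\cN_k(u(\tau))\le C_2e^{-\gamma(\tau-\tau_0)}\cN_k(u_0)+C_2[K]_{k+4},
\end{equation}
where $C_2\ge1$ does not depend on $\ell$ or $\tau_0$. Take $\varepsilon_0=\varepsilon_1/(4C_2)$. The right side of (\ref{glob}) is then at most $\varepsilon_1/2$, so the solution exists for all $\tau\ge\tau_0$. Lemma \ref{limit} gives a global flood which satisfies (\ref{glob}), and (\ref{contr}) gives its uniqueness.

\vskip 2pt\noindent
{\bf 2.} {\it The well problem.} Let $u^{\tau_0}$ be the flood with the value $0$ at $\tau_0$. By (\ref{glob}), $\cN_k(u^{\tau_0})\le C_2[K]_{k+4}$. By (\ref{contr}), for $\tau_0'<\tau_0\le\tau$,
\[
N_{k-3}\big(u^{\tau_0}-u^{\tau_0'}\big)(\tau)\le Ce^{-\gamma(\tau-\tau_0)} .
\]
So $u^{\tau_0}$ converges, as $\tau_0\to-\infty$, to a flood $u^K$ defined for all $\tau\in\R$. Letting $\tau'\to-\infty$ in (\ref{contr}) shows that $u^K$ is unique among floods with $\cN_k\le\varepsilon_1$. The second estimate in (2) is (\ref{contr}) with $\bar u=u^K$. This proves (1)--(3). In particular $u^I=0$.

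\vskip 2pt\noindent
{\bf 3.} {\it The shape of the shock.} Let $u$ be one of these floods and let $t_i=e^{\tau_i}\to\infty$. The functions
\[
s_i(t,x)=s(t_it,\sqrt{t_i}\,x),\qquad v_i(t,x)=\sqrt{t_i}\,v(t_it,\sqrt{t_i}\,x)
\]
solve (\ref{BL}) in the medium $K(\sqrt{t_i}\,x)$, which tends to $I$ at every $x\ne0$. They correspond to the translates $u(\cdot+\tau_i)$. These translates are uniformly Lipschitz, so a subsequence converges locally uniformly to a function $u_\infty$, defined for all $\tau\in\R$, with $\cN_k(u_\infty)\le\varepsilon_1$. Then $s_i$ converges almost everywhere to the saturation defined by $u_\infty$. By Lemma \ref{vel}, $v_i-x/|x|^2$ is bounded in $L^\infty_tL^2_x$, and we may assume that it converges weakly-$*$.

We can pass to the limit in the two conservation laws. We can also pass to the limit in Darcy's law, written as the orthogonality of $(\lambda K)^{-1}v$ to divergence free test fields supported in $x\ne0$. By Lemma \ref{equiv}, $u_\infty$ is a flood for $K=I$, and so $u_\infty=0$ by Step 2. Hence $h\to0$ uniformly as $t\to\infty$. Interpolation with the bound for $|h|_k$ proves (4). \qed

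\subsection{Proof of Theorem \ref{nonuniq}}
Here $K=I$ and $\theta>1$. By Lemma \ref{modes} we can choose $n$ so that $\beta=\alpha_n-1>(\theta-1)/2$. We then choose $\gamma<1-\theta$ with $|\gamma|<2\beta$. Let
\[
\bar u=e^{\beta\tau}U(\zeta)\cos ny
\]
be the solution of (\ref{lin}) given by that lemma. It satisfies $\cN_{k+3}(\bar u)\le Ce^{\beta\tau}$. By Lemma \ref{vel}(3), $F$ is analytic near $0$ as a map from $\cX^{k+3}$ to the space with norm $N_k$. Its derivative at $0$ is the right side of (\ref{lin}). So for $\tau$ sufficiently negative,
\[
N_k\big(F(\bar u)-\bar u_\tau\big)\le Ce^{2\beta\tau}.
\]

Solve (\ref{gal}) with $\ell\ge n$ and $u_0=\bar u(\tau_0)$, and put $Y=u-\bar u$. As long as $\cN_k(u)$ and $\cN_{k+3}(\bar u)$ are at most $\varepsilon_1$, case (a) of Proposition \ref{key} gives
\[
\frac12\frac{d}{d\tau}(Y,Y)_k=\big(Y,F(u)-F(\bar u)\big)_k+\big(Y,F(\bar u)-\bar u_\tau\big)_k
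\le|\gamma|(Y,Y)_k+Ce^{2\beta\tau}(Y,Y)_k^{1/2}.
\]
Since $Y(\tau_0)=0$ and $|\gamma|<2\beta$, this inequality and Lemma \ref{jac} yield
\begin{equation}\label{unst}
N_k(u-\bar u)\le Ce^{2\beta\tau},\qquad\cN_k(u)\le Ce^{\beta\tau},
\end{equation}
with $C$ independent of $\ell$ and $\tau_0$. Choose $\tau_1$ so negative that these bounds give $\cN_k(u)\le\varepsilon_1/2$ and $\cN_{k+3}(\bar u)\le\varepsilon_1$ for $\tau\le\tau_1$. The solutions then exist on $[\tau_0,\tau_1]$, and Lemma \ref{limit} gives a flood $u^{\tau_0}$ which satisfies (\ref{unst}).

For $\tau_0'<\tau_0\le\tau\le\tau_1$, it follows from (\ref{contr}) and (\ref{unst}) that
\[
N_{k-3}\big(u^{\tau_0}-u^{\tau_0'}\big)(\tau)\le Ce^{|\gamma|(\tau-\tau_0)}e^{2\beta\tau_0}.
\]
The right side tends to $0$ as $\tau_0\to-\infty$. The limit is a flood on $(-\infty,\tau_1]$ which satisfies (\ref{unst}). Its rotations by angles in $[0,2\pi/n)$ have different leading terms, so they are distinct solutions of the well problem. Finally, (\ref{evol}) is autonomous for $K=I$. The translates of $u$ in $\tau$ therefore start arbitrarily close to the radial wave in $\cX^k$ and reach a fixed distance from it. This is the asserted instability. \qed

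\section{Conclusion and further remarks}
Apart from the borderline cases $\lambda(s_*)=\lambda(0)$ and $\theta=1$, which we have not treated, the radial wave falls into one of three regimes.
\begin{itemize}
\item If $\lambda(s_*)<\lambda(0)$ and $\theta<1$, it is globally nonlinearly stable.
\item If $\lambda(s_*)<\lambda(0)$ and $\theta>1$, it is nonlinearly unstable and it is not the only entropy solution of the well problem.
\item If $\lambda(s_*)>\lambda(0)$, its linearization has unbounded growth exponents. We make no nonlinear statement in this regime.
\end{itemize}

Theorem \ref{main} is a perturbative result in two dimensions. The perturbed initial waves have the back state $s_*$, which by Proposition \ref{type} is the state produced by injection. Uniqueness is proved among small floods, and not among all bounded entropy solutions.

With gravity, or with a fractional flow that depends on $x$, the sonic back state varies along the shock. One then expects the shock to be an envelope of characteristics, as in \cite{Lai}, on some parts of the front and to be non-sonic on others. The method of this paper does not cover that situation.

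\section{Appendix: Corey models}
A Corey model has the phase mobilities
\[
\lambda_w=s^{n_w},\qquad\lambda_o=M(1-s)^{n_o},\qquad\lambda=\lambda_w+\lambda_o,\qquad f=\lambda_w/\lambda .
\]
For unit end-point permeabilities, $M>0$ is the viscosity of the water divided by that of the oil.

\begin{prop}\label{corey}
If $n_w,n_o>1$, then {\rm(A1)} and {\rm(A3)} hold, and $0<\mu<1$ on $[s_*,1)$.
\end{prop}

\begin{proof}
We have
\begin{equation}\label{fp}
f'=f(1-f)\Big(\frac{n_w}{s}+\frac{n_o}{1-s}\Big),
\end{equation}
and so $f'(1)=0$. The function $T=sf'/f$ tends to $n_w>1$ as $s\to0$ and to $0$ as $s\to1$.

Consider a point at which $T\le1$. Since $\lambda=\lambda_w/f$, we have $\lambda'/\lambda=(n_w-T)/s\ge(n_w-1)/s>0$ there. With (\ref{fp}) this gives
\[
f'\lambda'\ge n_w(n_w-1)\frac{f(1-f)\lambda}{s^2}=(1-f)\lambda_w'' .
\]
Differentiating $\lambda_w=f\lambda$ twice, we obtain
\begin{equation}\label{cor}
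(\lambda f')'=(1-f)\lambda_w''-f\lambda_o''-f'\lambda'\le-f\lambda_o''<0 .
\end{equation}
Hence $\lambda f''<-\lambda'f'<0$, so that $f''<0$ and $0<\mu<1$ wherever $T\le1$.

At any zero of $sf'-f$ in $(0,1)$, the derivative $sf''$ is therefore negative. So there is exactly one zero $s_*$. The function $f(s)/s$ increases on $(0,s_*)$, and $T\le1$ on $[s_*,1)$. Finally (\ref{cor}) gives $\mu\le\lambda'f'/(f\lambda_o'')=O(1-s)$ as $s\to1$.
\end{proof}

For $n_w=n_o=2$ one finds
\[
s_*=\sqrt{\frac{M}{1+M}},\qquad\frac{\lambda(s_*)}{\lambda(0)}=2(1-s_*).
\]
Thus Theorem \ref{main} applies exactly when $M>\frac13$. This includes the range $\frac13<M<1$, in which $\lambda(1)>\lambda(0)$ and a sharp water--oil interface would be unstable.

The assumptions of Theorem \ref{nonuniq} can also be met. Take a Corey model which satisfies (A2), a point $s_0\in(s_*,1)$, and a number $0<\delta<\mu(s_0)$. Choose $\chi\in C_c^\infty(\R)$ with $\chi''(0)=\max\chi''=1$. Keep $\lambda$ unchanged and replace $f$ by
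\[
f(s)+(1-\delta)\,|f''(s_0)|\,a^2\chi\Big(\frac{s-s_0}{a}\Big).
\]
For small $a>0$ this perturbation is small in $C^1$. It preserves (A1), (A2) and the monotonicity of the phase mobilities $f\lambda$ and $(1-f)\lambda$. As $a\to0$, the new value of $\mu$ at $s_0$ tends to $\mu(s_0)/\delta>1$. So $\theta>1$ for small $a$.

\begin{thebibliography}{99}

\bibitem{Al} {\sc S. Alinhac}, {\em Existence d'ondes de rar\'efaction pour des syst\`emes quasi-lin\'eaires hyperboliques multidimensionnels}, Comm. Partial Differential Equations, 14 (1989) 173--230.

\bibitem{BuLe} {\sc S. E. Buckley and M. C. Leverett}, {\em Mechanism of fluid displacement in sands}, Trans. AIME, 146 (1942) 107--116.

\bibitem{CFG} {\sc \'A. Castro, D. Faraco and B. Gebhard}, {\em Entropy solutions to macroscopic IPM}, arXiv:2309.03637.

\bibitem{ChKu} {\sc P. L. K. C. Chang and K. Kumar}, {\em Linear stability analysis of two-phase, two-component flow in porous media}, arXiv:2606.19922.

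\bibitem{ChNe} {\sc N. Chemetov and W. Neves}, {\em The generalized Buckley--Leverett system: solvability}, Arch. Ration. Mech. Anal., 208 (2013) 1--24.

\bibitem{CCS} {\sc C. H. A. Cheng, D. Coutand and S. Shkoller}, {\em Global existence and decay for solutions of the Hele-Shaw flow with injection}, Interfaces Free Bound., 16 (2014) 297--338.

\bibitem{Cho} {\sc A. J. Chorin}, {\em The instability of fronts in a porous medium}, Comm. Math. Phys., 91 (1983) 103--116.

\bibitem{Ha} {\sc J. Hagoort}, {\em Displacement stability of water drives in water-wet connate-water-bearing reservoirs}, Soc. Pet. Eng. J., 14 (1974) 63--74.

\bibitem{HiYo} {\sc F. J. Hickernell and Y. C. Yortsos}, {\em Linear stability of miscible displacement processes in porous media in the absence of dispersion}, Stud. Appl. Math., 74 (1986) 93--115.

\bibitem{JiSv} {\sc H. Jia and V. \v Sver\'ak}, {\em Are the incompressible 3d Navier--Stokes equations locally ill-posed in the natural energy space?}, J. Funct. Anal., 268 (2015) 3734--3766.

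\bibitem{Lai} {\sc G. Lai}, {\em On the expansion of a wedge of van der Waals gas into vacuum III: interaction of fan-shock-fan composite waves}, arXiv:2505.09072.

\bibitem{LaiSheng} {\sc G. Lai and W. C. Sheng}, {\em Wave interactions for the two-dimensional self-similar Euler equations of nonconvex gases}, arXiv:2611.31980.

\bibitem{LuPl} {\sc S. Luckhaus and P. I. Plotnikov}, {\em Entropy solutions to the Buckley--Leverett equations}, Siberian Math. J., 41 (2000) 329--348.

\bibitem{LVM} {\sc P. Luna-Velasco and F. Mengual}, {\em Mixing zone dynamics for the Saffman--Taylor instability with viscosity jump}, arXiv:2610.34504.

\bibitem{SaTa} {\sc P. G. Saffman and G. I. Taylor}, {\em The penetration of a fluid into a porous medium or Hele-Shaw cell containing a more viscous liquid}, Proc. Roy. Soc. London A, 245 (1958) 312--329.

\bibitem{ScTv} {\sc H. J. Schroll and A. Tveito}, {\em Local existence and stability for a hyperbolic-elliptic system modeling two-phase reservoir flow}, Electron. J. Differential Equations, 2000, no. 4.

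\bibitem{SCH} {\sc M. Siegel, R. E. Caflisch and S. Howison}, {\em Global existence, singular solutions, and ill-posedness for the Muskat problem}, Comm. Pure Appl. Math., 57 (2004) 1374--1411.

\bibitem{Ta} {\sc M. E. Taylor}, {\em Partial differential equations III: Nonlinear equations}, second ed., Springer, 2011.

\bibitem{Vi} {\sc M. Vishik}, {\em Instability and non-uniqueness in the Cauchy problem for the Euler equations of an ideal incompressible fluid. Part I}, arXiv:1805.09426.

\bibitem{We} {\sc H. J. Welge}, {\em A simplified method for computing oil recovery by gas or water drive}, Trans. AIME, 195 (1952) 91--98.

\bibitem{Yo} {\sc Y. C. Yortsos}, {\em Stability of displacement processes in porous media in radial flow geometries}, Phys. Fluids, 30 (1987) 2928--2935.

\bibitem{YoHi} {\sc Y. C. Yortsos and F. J. Hickernell}, {\em Linear stability of immiscible displacement in porous media}, SIAM J. Appl. Math., 49 (1989) 730--748.

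\end{thebibliography}
\end{document}
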